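\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lema}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teor]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\hol}{\mathrm{C}}
\newcommand{\sob}{\mathrm{W}}
\newcommand{\set}{\mathcal{O}}
\newcommand{\dif}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathfrak{d}}
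\newcommand{\loc}{\mathrm{loc}}

\title{On the principle of smooth fit for non-convex singular and mixed
singular/switching control problems in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove the principle of smooth fit for the singular control of a
non-degenerate multidimensional diffusion, with or without regime switching. The
coefficients are variable, and no convexity is required of the costs or of the
value function. Outside the switching region, the Hessian of the value function
is continuous at every free boundary point from which no jump is optimal. Nothing
is assumed about the shape of the free boundary. Both the condition and the
conclusion are sharp. We then show that a reflecting portion of the free boundary
is a $\hol^{1,\alpha}$ hypersurface near each non-degenerate point of positive
density, and is $\hol^{\infty}$ wherever the optimal direction is not tangent to
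it. The results are local and hold for every smooth gradient constraint.
\end{abstract}

\section{Introduction}

The principle of smooth fit asserts that the value function of a singular
stochastic control problem is twice continuously differentiable across the
boundary at which the controller starts to act. Since Bene\v{s}, Shepp and
Witsenhausen \cite{BSW} it has been the main tool for solving such problems in
one dimension. In several dimensions it is the first step towards the regularity
of the free boundary, and hence towards the construction of an optimal control by
reflection. The principle is not always true, and the question is where it holds.

We study this question in the model of Kelbert and Moreno-Franco \cite{KM}. The
state evolves in a bounded domain $\set\subset\R^{d}$ as
\begin{equation}\label{sde}
\der X_{t}=-b_{I_{t}}(X_{t})\der t+\sigma_{I_{t}}(X_{t})\der W_{t}
-\mathbf{n}_{t}\der\zeta_{t},
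\end{equation}
until its exit time $\tau$. Here $W$ is a Brownian motion. The controller chooses
the unit vectors $\mathbf{n}_{t}$, the non-decreasing process $\zeta$ and the
piecewise constant regime $I_{t}\in\mathbb{I}=\{1,\dots,m\}$. The value function
is
\begin{equation}\label{vf}
V_{\ell}(x)=\inf\E_{x,\ell}\bigg[\int_{[0,\tau)}e^{-r(t)}
\big[h_{I_{t}}(X_{t})\der t+g_{I_{t}}(X_{t-})\circ\der\zeta_{t}\big]
+\sum_{t<\tau,\ I_{t-}\neq I_{t}}e^{-r(t)}\vartheta_{I_{t-},I_{t}}\bigg],
\end{equation}
where $r(t)=\int_{0}^{t}c_{I_{s}}(X_{s})\der s$, and the symbol $\circ$ indicates
that a jump of $X$ costs the integral of $g$ along the segment travelled. It is
proved in \cite{KM} that $V_{\ell}\in\hol^{0,1}\cap\sob^{2,\infty}_{\loc}$. The
construction of an optimal strategy is left open there, and the $\hol^{1}$
regularity of the free boundary is proposed as the way to it.

Even with a single regime, the general theory stops at $\sob^{2,\infty}_{\loc}$;
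see Evans \cite{Ev}, Wiegner \cite{Wi} and Ishii and Koike \cite{IK}. As far as we
know, the multidimensional results that go further rely on convexity or on
explicit solutions. Soner and Shreve \cite{SS89} proved smooth fit and regularity
of the free boundary for a planar Brownian motion with a strictly convex running
cost. For convex problems in higher dimensions there are results when the control
acts along one direction, or along finitely many fixed directions
\cite{SS91,WCM}. The most recent one is due to Chen and Qian \cite{CQ}, who treat
the concave value function of a transaction cost problem. Kruk \cite{Kr} and
Dianetti and Ferrari \cite{DF} characterize optimal controls without proving
regularity of the free boundary, again under convexity.

Without convexity a new phenomenon appears. Besides \emph{reflecting} boundaries
there are \emph{repelling} ones, from which the state is made to jump. De Angelis,
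Ferrari and Moriarty \cite{DFM1,DFM2} found both types in solvable two-dimensional
models, and showed that smooth fit can break down at the repelling ones. In a
general problem the two types of points may accumulate on each other, and the free
boundary may be a Cantor set.

We obtain two results, valid in every dimension and with no convexity of the
costs.
\begin{enumerate}
\item Outside the switching region, an optimal jump is the only obstruction to
smooth fit. The Hessian of $V_{\ell}$ is continuous at \emph{every} free boundary
point from which no jump is optimal; see Theorem \ref{M1}.
\item The regularity theory of Caffarelli \cite{Ca77} and Kinderlehrer and
Nirenberg \cite{KN} for the obstacle problem has a counterpart for reflecting free
boundaries; see Theorem \ref{M2}. In particular, the $\hol^{1}$ regularity asked
for in \cite{KM} holds at the non-degenerate points of positive density of a
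reflecting portion. It can fail if either of these two conditions is dropped.
\end{enumerate}

Some of our tools have earlier sources. The idea of regarding
$g^{2}-|\D V|^{2}$ as the solution of an obstacle problem is from \cite{SS89}.
Regularity is transferred to $V$ by integration along a fixed control direction in
\cite{SS91,CQ}. The equation in Lemma \ref{L1}(i) has the structure of the dam
problem, and Lemma \ref{L1}(ii) adapts the classical monotonicity of the saturation
in that problem \cite{Alt}. Following the Hessian from one scale to the next is in
the spirit of \cite{ALS,FS}, and Lemma \ref{L3} uses the compactness scheme of
\cite{DS}. The main new argument is in Subsection \ref{S31}. The changes of the
averaged Hessian between scales need not be summable at a fixed point. We move the
point along optimal jumps while changing the scale, so that each error is bounded
by the distance travelled.

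Section \ref{S2} states the results and reduces them to a local problem. Smooth
fit is proved in Section \ref{S3} and the regularity of the free boundary in
Section \ref{S4}. Section \ref{S5} returns to the control problem, and Section
\ref{S6} lists what remains open. The appendix contains the proofs of Lemmas
\ref{L1}, \ref{L2} and \ref{L3}. We use the standard linear elliptic theory as
found in \cite{GT}.

\section{Model formulation, assumptions and main results}\label{S2}

The admissible controls in \eqref{sde}--\eqref{vf} are those of \cite{KM}. Put
$a_{\ell}=\frac12\sigma_{\ell}\sigma_{\ell}^{\mathrm T}$ and
\[
\dif_{\ell}u=\tr[a_{\ell}\D^{2}u]-\langle b_{\ell},\D u\rangle,\qquad
\mathcal{M}_{\ell}V=\min_{\kappa\neq\ell}\{V_{\kappa}+\vartheta_{\ell,\kappa}\}.
\]
The Hamilton--Jacobi--Bellman (HJB) equation of the problem is
\begin{equation}\label{hjb}
\max\{[c_{\ell}-\dif_{\ell}]V_{\ell}-h_{\ell},\ |\D V_{\ell}|-g_{\ell},\
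V_{\ell}-\mathcal{M}_{\ell}V\}=0\ \text{ in }\set,\qquad
V_{\ell}=0\ \text{ on }\partial\set.
\end{equation}

\subsection{Assumptions and main results}

\begin{enumerate}[label=(H\arabic*)]
\item The set $\set$ is open, bounded and convex, with boundary of class
$\hol^{4,\alpha'}$.
\item The costs $\vartheta_{\ell,\kappa}\geq0$ satisfy the triangle inequality,
and there is no loop of zero cost.
\item The functions $a_{\ell},b_{\ell},c_{\ell},h_{\ell},g_{\ell}$ belong to
$\hol^{2,\alpha'}(\overline{\set})$ and $\sigma_{\ell}$ is Lipschitz. On
$\overline{\set}$, the matrix $a_{\ell}$ is positive definite, $c_{\ell}>0$,
$g_{\ell}>0$ and $h_{\ell}\geq0$.
\end{enumerate}
By the two main theorems of \cite{KM}, $V$ is then the unique non-negative a.e.\
solution of \eqref{hjb} with components in
$\hol^{0,1}(\overline{\set})\cap\sob^{2,\infty}_{\loc}(\set)$. Assumptions (H1) and
(H2) are needed only to quote this fact.

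Let $\set_{\ell}=\{x\in\set:V_{\ell}<\mathcal{M}_{\ell}V\}$ be the open set where
switching is not optimal. With a single regime it is all of $\set$. The action
region, the inaction region and the free boundary are
\[
\cN_{\ell}=\{x\in\set_{\ell}:|\D V_{\ell}|=g_{\ell}\},\qquad
\cC_{\ell}=\set_{\ell}\setminus\cN_{\ell},\qquad
\Gamma_{\ell}=\partial\cC_{\ell}\cap\set_{\ell}.
\]

\begin{defi}\label{def}
A point $x\in\cN_{\ell}$ is a \emph{jump point} if there is a non-constant
Lipschitz path $\gamma:[0,1]\to\set_{\ell}$ with $\gamma(0)=x$ and
\begin{equation}\label{jump}
V_{\ell}(x)=V_{\ell}(\gamma(1))+\int_{0}^{1}g_{\ell}(\gamma)|\gamma'|\,\der s.
\end{equation}
Otherwise $x$ is a \emph{reflecting point}.
\end{defi}

Thus $x$ is a jump point when some instantaneous displacement from $x$ is optimal.
Reflecting points belong to $\Gamma_{\ell}$. An optimal displacement that is
continued as far as possible ends either on $\partial\set_{\ell}$ or at a
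reflecting point; see Section \ref{S5}.

\begin{teor}[Smooth fit]\label{M1}
Assume {\rm(H1)--(H3)} and let $x_{0}\in\Gamma_{\ell}$ be a reflecting point. Then
$V_{\ell}$ is twice differentiable at $x_{0}$, and
$\D^{2}V_{\ell}(x)\to\D^{2}V_{\ell}(x_{0})$ as $x\to x_{0}$ through the points
where $\D V_{\ell}$ is differentiable. Moreover,
\[
[c_{\ell}-\dif_{\ell}]V_{\ell}=h_{\ell}\quad\text{and}\quad
\D^{2}V_{\ell}\,\D V_{\ell}=g_{\ell}\D g_{\ell}\qquad\text{at }x_{0}.
\]
If all points of $\Gamma_{\ell}$ near $x_{0}$ are reflecting, then $V_{\ell}$ is of
class $\hol^{2}$ in a neighborhood of $x_{0}$.
\end{teor}

In $\cC_{\ell}$, the quantity
$F_{\ell}=\frac12\tr[a_{\ell}\D^{2}(g_{\ell}^{2}-|\D V_{\ell}|^{2})]$ is a
continuous function of $(x,V_{\ell},\D V_{\ell},\D^{2}V_{\ell})$; see \eqref{F}.
For instance, if $a_{\ell}$ is the identity, $b_{\ell}=0$ and
$c_{\ell}=g_{\ell}=1$, then
$F_{\ell}=\langle\D h_{\ell},\D V_{\ell}\rangle-|\D V_{\ell}|^{2}
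-|\D^{2}V_{\ell}|^{2}$. By Theorem \ref{M1}, $F_{\ell}$ has a limit
$F_{\ell}(x_{0})$ at each reflecting point. We call $x_{0}$ \emph{non-degenerate}
if $F_{\ell}(x_{0})>0$.

\begin{teor}[Regularity of the free boundary]\label{M2}
Assume {\rm(H1)--(H3)} and that the data are $\hol^{\infty}$ in $\set$. Let
$x_{0}\in\Gamma_{\ell}$ be a non-degenerate reflecting point, and suppose that one
of the following conditions holds.
\begin{enumerate}[label={\rm(\alph*)}]
\item All points of $\Gamma_{\ell}$ near $x_{0}$ are reflecting, and
$\limsup_{r\to0}r^{-d}|\cN_{\ell}\cap B_{r}(x_{0})|>0$.
\item For some sequence $r_{j}\downarrow0$, the sets $(\cN_{\ell}-x_{0})/r_{j}$
converge locally in the Hausdorff sense to a half-space
$\{\langle x,e\rangle\leq0\}$, where $|e|=1$ and
$\langle\D V_{\ell}(x_{0}),e\rangle<0$.
\end{enumerate}
Then, near $x_{0}$ and for every $\alpha\in(0,1)$, $\Gamma_{\ell}$ is a
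$\hol^{1,\alpha}$ hypersurface of reflecting points which separates $\cC_{\ell}$
from $\inte\cN_{\ell}$, and
$V_{\ell}\in\hol^{2,\alpha}(\cC_{\ell}\cup\Gamma_{\ell})$.

Suppose in addition that $\D V_{\ell}(x_{0})$ is not tangent to $\Gamma_{\ell}$,
which is automatic in case {\rm(b)}. Then, near $x_{0}$, $\Gamma_{\ell}$ is
$\hol^{\infty}$, and $V_{\ell}$ is $\hol^{\infty}$ up to $\Gamma_{\ell}$ from each
side and is $\hol^{2,1}$, but not $\hol^{3}$, across it.
\end{teor}

Condition (b) concerns one point and one sequence of scales. That the neighboring
points are reflecting is then part of the conclusion.

\begin{rem}\label{ex}
The following examples explain the hypotheses. We take identical regimes and
positive switching costs, so that $\set_{\ell}=\set$, and we omit $\ell$.

(i) \emph{Smooth fit can fail at jump points.} Let $\set=(-2,2)$, $a=c=g=1$, $b=0$
and $h=1+\coth1$. Then $V=h-\cosh x/\sinh1$ for $|x|\leq1$, and $V=2-|x|$ for
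$|x|\geq1$. The points $\pm1$ are jump points, and $V''$ is discontinuous there.

(ii) \emph{The free boundary need not be a hypersurface.} Take smooth
coefficients, and let $u$ solve $[c-\dif]u=1$ in $\set$ with $u=0$ on
$\partial\set$. Let $K\subset\set\cap\{\D u\neq0\}$ be compact and totally
disconnected, and let $\chi\geq0$ be a smooth function with zero set $K$. For $h=1$
and $g=(|\D u|^{2}+\chi)^{1/2}$ we have $V=u$ and $\Gamma=\cN=K$, and every point of
$K$ is reflecting. Taking $|K|>0$ shows that non-degeneracy is needed in Theorem
\ref{M2}(a). Taking $\chi=|x-x_{0}|^{2}$ shows that positive density is needed.
\end{rem}

\subsection{A local problem with a general gradient constraint}

Let $\Omega\subset\R^{d}$ be open and let $u\in\sob^{2,\infty}_{\loc}(\Omega)$
satisfy
\begin{equation}\label{loc}
\max\{f(x,u,\D u)-\tr[a(x)\D^{2}u],\ H(x,\D u)\}=0\quad\text{a.e. in }\Omega.
\end{equation}
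We assume that $a$ is symmetric and positive definite, that $a$ and $f$ are locally
Lipschitz, and that $H=H(x,p)$ is of class $\hol^{2}$. It need not be convex in
$p$. Define
\[
w=-H(x,\D u),\qquad G=\tr[a\D^{2}u]-f(x,u,\D u),\qquad \nu=H_{p}(x,\D u).
\]
Then $w\geq0$, $G\geq0$ and $wG=0$ a.e. The functions $w$ and $\nu$ are locally
Lipschitz, and $G$ is locally bounded. Put $\cC=\{w>0\}$, $\cN=\{w=0\}$ and
$\Gamma=\partial\cC\cap\Omega$. Let $\Phi_{s}$ be the flow of the vector field
$-\nu$, and let
\[
\lambda(x)=\inf\{s\geq0:\Phi_{s}x\in\cC\}\in[0,\infty].
\]
This function measures the length of the optimal jump from $x$. It is upper
semicontinuous because $\cC$ is open. We call $x\in\cN$ \emph{reflecting} if
$\lambda(x)=0$.

\begin{teor}\label{T1}
If $x_{0}$ is reflecting, then $\D^{2}u$ has an essential limit at $x_{0}$. If all
points of $\Gamma$ near $x_{0}$ are reflecting, then $u$ is of class $\hol^{2}$ near
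$x_{0}$.
\end{teor}

If $A$ is this limit, the Lipschitz constant of $\D u(x)-Ax$ on $B_{r}(x_{0})$
tends to $0$ with $r$. Hence $u$ is twice differentiable at $x_{0}$. Since $w$ has
a minimum at $x_{0}$ and $x_{0}\in\partial\cC$, we obtain
\begin{equation}\label{fit}
\D w(x_{0})=0,\qquad \D w(x)\to0\ \text{ as }x\to x_{0},\qquad G(x_{0})=0.
\end{equation}

If $a,f,H$ are $\hol^{\infty}$, then $u\in\hol^{\infty}(\cC)$. Differentiating
$w=-H(x,\D u)$ twice, and $G=0$ once in the direction $\nu$, we get
$\tr[a\D^{2}w]=F$ in $\cC$, where
\begin{equation}\label{F}
\begin{split}
F={}&\tr[(\partial_{\nu}a)\D^{2}u]-\partial_{\nu}[f(x,u,\D u)]\\
&-\tr\big[a\big(H_{xx}+H_{xp}\D^{2}u+\D^{2}uH_{px}+\D^{2}uH_{pp}\D^{2}u\big)\big].
\end{split}
\end{equation}
This is a smooth function of $(x,u,\D u,\D^{2}u)$.

\begin{teor}\label{T2}
If $a,f,H$ are $\hol^{\infty}$, then Theorem \ref{M2} holds for \eqref{loc}, with
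$u,\nu,F,\cC,\cN,\Gamma$ in place of
$V_{\ell},\D V_{\ell},F_{\ell},\cC_{\ell},\cN_{\ell},\Gamma_{\ell}$.
\end{teor}

\begin{rem}\label{sharp}
The continuity in Theorem \ref{T1} cannot be improved to Dini continuity, even if
the data and $\Gamma$ are smooth and all points of $\Gamma$ are reflecting and
non-degenerate. Let $d=2$, $a=I$, $H=p_{2}$ and
$\varphi(s)=\operatorname{sgn}(s)e^{-1/|s|}$. Put
$w=\frac12[(x_{1}-\varphi(x_{2}))^{+}]^{2}$,
$F=\frac12\Delta[(x_{1}-\varphi(x_{2}))^{2}]$ and
\[
u(x)=-\int_{-1}^{x_{2}}w(x_{1},s)\der s,\qquad
f(x)=-\int_{-1}^{x_{2}}F(x_{1},s)\der s-\partial_{2}w(x_{1},-1).
\]
Near the origin, $f$ is smooth, $F$ is close to $1$ and
$\Delta u-f=\int_{-1}^{x_{2}}F(x_{1},s)\mathbf 1_{\{\varphi(s)\geq x_{1}\}}\der s$.
So \eqref{loc} holds there. For small $x_{1}<0$, $(\Delta u-f)(x_{1},0)$ is
comparable to $1/|\log|x_{1}||$.
\end{rem}

\section{Smooth fit at reflecting points}\label{S3}

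Fix $x_{0}\in\Omega$. After a linear change of variables we may assume that
$a(x_{0})=I$ and that $\frac12I\leq a\leq2I$ on a ball
$B_{R}=B_{R}(x_{0})\Subset\Omega$. Multiplying $H$ by a positive constant, we may
also assume that $|\nu|\leq1$ on $B_{R}$. Choose $t_{0}\in(0,R/100)$ so small that
the flow changes distances between points of $B_{7R/8}$ by a factor between
$\frac12$ and $2$ when $|s|\leq t_{0}$. In this section, $C$ denotes constants that
depend only on $d$, $R$, $t_{0}$, the data and
$\|u\|_{\sob^{2,\infty}(B_{R})}$.

\begin{lema}\label{L1}
\begin{enumerate}[label={\rm(\roman*)}]
\item $|\dv(a\D w+G\nu)|\leq C$ in $B_{R}$, in the sense of distributions.
\item $G\leq C\lambda$ a.e.\ in $B_{R/2}$.
\item If $B_{4\rho}(z)\subset B_{R}$ and $w$ has a zero in
$\overline B_{\rho}(z)$, then
\[
\sup_{B_{\rho}(z)}w\leq C\rho\big(\rho+\|G\|_{\mathrm L^{\infty}(B_{4\rho}(z))}\big).
\]
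\end{enumerate}
\end{lema}

By (ii), $G$ tends to zero at a reflecting point. This does not give the
continuity of $\D^{2}u$ by elliptic estimates, since $G$ need not be Dini
continuous; see Remark \ref{sharp}.

We shall also use the following identity. Let $\gamma:[0,h]\to B_{R/2}$ be a
trajectory of the flow, and for $|\xi|<R/2$ put
\begin{equation}\label{v}
v(\xi)=u(\gamma(h)+\xi)-u(\gamma(h))-u(\gamma(0)+\xi)+u(\gamma(0))
-\int_{0}^{h}\langle H_{x}(\gamma,\D u(\gamma)),\xi\rangle\der s.
\end{equation}
The derivative of $u(\gamma+\xi)-u(\gamma)$ along the trajectory is
$-\langle\nu(\gamma),\D u(\gamma+\xi)-\D u(\gamma)\rangle$. Expanding $H$ to first
order at $(\gamma,\D u(\gamma))$ and using that $\D u$ is Lipschitz, we get
\begin{equation}\label{tay}
v(\xi)=\int_{0}^{h}[w(\gamma+\xi)-w(\gamma)]\der s+O(h|\xi|^{2}).
\end{equation}

Now let $x_{0}$ be reflecting. There are arbitrarily small $t\in(0,t_{0})$ with
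$\Phi_{t}x_{0}\in\cC$. Fix one of them, and choose $\rho_{*}\in(0,t)$ such that
\begin{equation}\label{stop}
\Phi_{s}y\in\cC\quad\text{whenever }|y-x_{0}|\leq2\rho_{*}\text{ and }
t-\rho_{*}\leq s\leq t.
\end{equation}
Fix also $x\in B_{\rho_{*}}(x_{0})$. For $s\in[0,t]$ and $0<\rho\leq\rho_{*}$, put
\[
z_{s}=\Phi_{s}x,\qquad Z(s,\rho)=\Phi_{s}(\overline B_{\rho}(x)),\qquad
E(s,\rho)=z_{s}+\tfrac{\rho}{4}\,a(z_{s})^{1/2}B_{1}(0).
\]
Then $E(s,\rho)\subset B_{\rho/2}(z_{s})\subset Z(s,\rho)\subset
\overline B_{2\rho}(z_{s})$. Define
\[
M(s,\rho)=\fint_{E(s,\rho)}\D^{2}u,\qquad
L(s,\rho)=\begin{cases}
\rho+\max_{Z(s,\rho)}\lambda&\text{if }Z(s,\rho)\cap\cN\neq\emptyset,\\
0&\text{otherwise.}\end{cases}
\]
In both cases $\lambda\leq L(s,\rho)$ on $Z(s,\rho)$. By \eqref{stop},
\begin{equation}\label{budget}
s+L(s,\rho)\leq t.
\end{equation}
The next lemma gives the cost of changing the scale and the cost of moving along a
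jump. Its constant does not depend on $t$, $\rho_{*}$ or $x$.

\begin{lema}\label{L2}
Let $s\in[0,t]$, $0<32\rho\leq\rho_{*}$ and $0\leq h\leq L(s,\rho)$. Then
\begin{align}
|M(s,32\rho)-M(s,\rho)|&\leq C[\rho+L(s,32\rho)],\label{mv}\\
|M(s+h,\rho)-M(s,\rho)|&\leq C[\rho+h+L(s+h,32\rho)].\label{mh}
\end{align}
If $L(s,\rho)>0$, then also $L(s+h,32\rho)>0$.
\end{lema}

\subsection{Proof of Theorem \ref{T1}}\label{S31}

\begin{proof}[Proof of Theorem \ref{T1}. Existence of the limit]
Choose an integer $J\geq1$ with $32^{J-1}\rho_{*}>t$. For integers $k\leq J+1$ put
\[
\rho_{k}=32^{k-J-1}\rho_{*},\qquad M_{k}(s)=M(s,\rho_{k}),\qquad
L_{k}(s)=L(s,\rho_{k}).
\]
We claim that
\begin{equation}\label{claim}
|M_{k_{0}}(0)-M_{0}(0)|\leq Ct\qquad\text{for every }k_{0}<0.
\end{equation}
Assume this for the moment. At a Lebesgue point $x$ of $\D^{2}u$ we have
$M_{k_{0}}(0)\to\D^{2}u(x)$ as $k_{0}\to-\infty$. The radius $\rho_{0}$ does not
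depend on $x$, so $M_{0}(0)$ is a continuous function of $x$. Thus $\D^{2}u$ is
within $Ct$ of a continuous function a.e.\ in $B_{\rho_{*}}(x_{0})$. Since $t$ is
arbitrarily small, $\D^{2}u$ has an essential limit at $x_{0}$.

To prove \eqref{claim} we construct two paths of pairs $(s,k)$, starting at
$(0,k_{0})$ and at $(0,0)$. Along each path $M_{k}(s)$ varies by at most $Ct$, and
the paths meet.

\emph{The first path.} Put $s_{k_{0}}=0$ and $s_{k+1}=s_{k}+L_{k}(s_{k})$ for
$k_{0}\leq k\leq J+1$. By \eqref{budget}, these numbers lie in $[0,t]$, and so
$\sum_{k}L_{k}(s_{k})\leq t$. Also $\sum_{k}\rho_{k}\leq2t$. By \eqref{mh} and
\eqref{mv},
\[
|M_{k+1}(s_{k+1})-M_{k}(s_{k})|\leq C[\rho_{k}+L_{k}(s_{k})+L_{k+1}(s_{k+1})],
\qquad k_{0}\leq k\leq J.
\]
Summing these inequalities and using \eqref{mh} once more, we obtain
\begin{equation}\label{pathA}
|M_{k}(s)-M_{k_{0}}(0)|\leq Ct\qquad\text{for }k_{0}\leq k\leq J\text{ and }
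s\in[s_{k},s_{k+1}].
\end{equation}
Every $s\in[0,s_{0})$ lies in some $[s_{k},s_{k+1})$ with $k<0$. The last assertion
of Lemma \ref{L2} then shows that $Z(s,\rho_{k+1})$ meets $\cN$. Hence
\begin{equation}\label{floor}
L_{0}(s)\geq\rho_{0}\qquad\text{for }0\leq s<s_{0}.
\end{equation}
If $s_{0}=0$, then \eqref{claim} is contained in \eqref{pathA}. Assume from now on
that $s_{0}>0$.

\emph{The second path.} For $0\leq j\leq J$ put $T_{j}=32^{j}\rho_{j}$. Then
$T_{0}=\rho_{0}$, $T_{j+1}=32^{2}T_{j}$ and $T_{J}>t$. Starting from
$(\sigma_{0},j_{0})=(0,0)$, we construct pairs $(\sigma_{n},j_{n})$ with
$0\leq j_{n}\leq J$ such that
\begin{equation}\label{inv}
\sigma_{n}<s_{j_{n}}\qquad\text{and}\qquad P_{n}:=L_{j_{n}}(\sigma_{n})\geq T_{j_{n}}.
\end{equation}
This holds for $n=0$ by \eqref{floor}. Since $P_{n}\leq t$, \eqref{inv} forces
$j_{n}\leq J-1$. Given $(\sigma_{n},j_{n})$, put $\sigma=\sigma_{n}+P_{n}$.

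If $\sigma\geq s_{j_{n}}$, we stop at the pair $(s_{j_{n}},j_{n})$, which is covered
by \eqref{pathA}. By \eqref{mh},
$|M_{j_{n}}(s_{j_{n}})-M_{j_{n}}(\sigma_{n})|\leq Ct$.

If $\sigma<s_{j_{n}}$, let $j$ be the largest index in $\{0,\dots,j_{n}+1\}$ for
which
\[
\sigma\geq s_{j}\qquad\text{or}\qquad L_{j}(\sigma)\geq T_{j}.
\]
The index $0$ qualifies by \eqref{floor}, so $j$ exists. If $\sigma\geq s_{j}$, then
$j<j_{n}$, and $\sigma<s_{j+1}$ by maximality. In this case we stop at
$(\sigma,j)$, which is covered by \eqref{pathA}, and we set $P_{n+1}=0$. Otherwise
we continue with $(\sigma_{n+1},j_{n+1})=(\sigma,j)$, which satisfies \eqref{inv}.

In both of the last two cases, maximality gives $L_{i}(\sigma)<T_{i}$ for
$j<i\leq j_{n}+1$. Thus either $L_{j_{n}+1}(\sigma)<T_{j_{n}+1}$, or $j=j_{n}+1$ and
$L_{j_{n}+1}(\sigma)=P_{n+1}$. We pass from $(\sigma_{n},j_{n})$ to $(\sigma,j_{n})$
by \eqref{mh}, and then to $(\sigma,j)$ by \eqref{mv}. Since $\rho_{i}\leq T_{i}$,
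this gives
\[
|M_{j}(\sigma)-M_{j_{n}}(\sigma_{n})|
\leq C\Big[P_{n}+P_{n+1}+\sum_{i=0}^{j_{n}+1}T_{i}\Big]\leq C[P_{n}+P_{n+1}],
\]
where the last step uses \eqref{inv}.

By \eqref{budget}, $\sum_{n}P_{n}\leq t$. Each $P_{n}$ in \eqref{inv} is at least
$\rho_{0}$, so the construction stops. It stops at a pair $(s,k)$ which is covered
by \eqref{pathA} and satisfies $|M_{k}(s)-M_{0}(0)|\leq Ct$. This proves
\eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}. Regularity in a neighborhood]
Let $\osc(x)$ be the limit, as $r\to0$, of the essential oscillation of $\D^{2}u$ on
$B_{r}(x)$. We must show that $\osc=0$ near $x_{0}$. This holds in $\cC$ by
Schauder's theory and on $\Gamma$ by the first part.

Let $x\in\inte\cN$ be close to $x_{0}$. Then $\lambda(x)$ is small, by upper
semicontinuity. For $s<\lambda(x)$ the point $\Phi_{s}x$ lies in $\cN$ and is not
reflecting, so it lies in $\inte\cN$. The point $\Phi_{\lambda(x)}x$ is reflecting.
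Along a trajectory in $\inte\cN$, \eqref{tay} gives $\D v(0)=0$. This says that
$(\gamma,p)=(\gamma,\D u(\gamma))$ solves
\begin{equation}\label{ham}
\gamma'=-H_{p}(\gamma,p),\qquad p'=H_{x}(\gamma,p).
\end{equation}
The flow $\Psi_{s}$ of this system is of class $\hol^{1}$, with
$\D\Psi_{s}=I+O(s)$. For $s<\lambda(x)$ and $y$ near $x$ we have
$(y,\D u(y))=\Psi_{-s}(\Phi_{s}y,\D u(\Phi_{s}y))$. Differentiating this identity,
we find that for a.e.\ such $y$,
\[
\D^{2}u(y)=[A_{21}+A_{22}\D^{2}u(\Phi_{s}y)]\,[A_{11}+A_{12}\D^{2}u(\Phi_{s}y)]^{-1},
\]
where the blocks $A_{ij}$ of $\D\Psi_{-s}$ are continuous in $y$. Hence
$\osc(x)\leq C\osc(\Phi_{s}x)$. The right side tends to $0$ as
$s\uparrow\lambda(x)$, by the first part applied at $\Phi_{\lambda(x)}x$.
\end{proof}

\section{Regularity of the free boundary}\label{S4}

In this section $a,f,H$ are smooth, and $x_{0}$ is reflecting with $F(x_{0})>0$. We
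now normalize so that $a(x_{0})=I$ and $F(x_{0})=1$. All statements refer to a small
neighborhood of $x_{0}$. By Theorem \ref{T1}, $F$ is as close to $1$ as we wish on
the part of $\cC$ in this neighborhood. Fix $\alpha\in(0,1)$; constants may now also
depend on $\alpha$ and on higher derivatives of the data.

Applying the maximum principle to $w-|\cdot-y|^{2}/(16d)$ in
$\cC\cap B_{\rho}(y)$, we get the usual lower bound
\begin{equation}\label{nd}
\sup_{B_{\rho}(y)}w\geq\frac{\rho^{2}}{16d}\qquad\text{for }y\in\overline{\cC}.
\end{equation}
We record three interior estimates. Put
\[
\dd(x)=\dist(x,\cN),\qquad
\Theta(x,\rho)=\min_{A}\Big(\fint_{B_{\rho}(x)}|\D^{2}u-A|^{2}\Big)^{1/2}.
\]
Let $x\in\cC$ and $\dd=\dd(x)$. In $\cC$, $\tr[a\D^{2}\partial_{k}u]$ is a smooth
function of the bounded quantities $(x,u,\D u,\D^{2}u)$. Scaled interior estimates,
applied to $\partial_{k}u$ minus an affine function, give on $B_{\dd/4}(x)$
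\begin{align}
\dd|\D^{3}u|+\dd^{2}|\D^{4}u|&\leq C[\Theta(x,\dd/2)+\dd],\label{i1}\\
\dd|\D F|+\dd^{2}|\D^{2}F|&\leq C[\Theta(x,\dd/2)+\dd].\label{i2}
\end{align}
Let $\Pi$ be a quadratic polynomial with $|\D^{2}\Pi|\leq4$. By the maximum
principle, the function $\tr[a\D^{2}(w-\Pi)]=F-\tr[a\D^{2}\Pi]$ is bounded on
$B_{\dd/4}(x)$ by its oscillation plus $C\dd^{-2}\sup|w-\Pi|$. So \eqref{i2} and
Schauder's estimates give
\begin{equation}\label{i3}
|\D^{2}(w-\Pi)(x)|+\dd|\D^{3}w(x)|
\leq C\Big[\dd^{-2}\sup_{B_{\dd/4}(x)}|w-\Pi|+\Theta(x,\dd/2)+\dd\Big].
\end{equation}

For $z\in\Gamma$, we say that $w$ is \emph{$\varepsilon$-flat in $B_{\rho}(z)$} if
there is an affine function $\pi$ with $\frac12\leq|\D\pi|\leq2$ such that
\[
\big|w-\tfrac12(\pi^{+})^{2}\big|\leq\varepsilon\rho^{2}\quad\text{in }B_{\rho}(z).
\]

\begin{lema}\label{L3}
Given $\kappa>0$, there are $C_{0}\geq1$ and
$\theta,\eta,\varepsilon_{0},r_{*}\in(0,\frac14)$, with
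$16C_{0}\sqrt{\varepsilon_{0}}<\theta$, for which the following holds. Let
$z\in\Gamma$, $B_{\rho}(z)\subset B_{r_{*}}(x_{0})$ and
$0<\varepsilon\leq\varepsilon_{0}$, and let $w$ be $\varepsilon$-flat in
$B_{\rho}(z)$ with the function $\pi$.
\begin{enumerate}[label={\rm(\roman*)}]
\item In $B_{7\rho/8}(z)$ we have
$\{\pi\leq-C_{0}\sqrt{\varepsilon}\rho\}\subset\inte\cN$ and
$\{\pi\geq C_{0}\sqrt{\varepsilon}\rho\}\subset\cC$.
\item Suppose that
\begin{equation}\label{small}
\rho+\dd|\D F|\leq\eta\varepsilon\quad\text{in }\cC\cap B_{\rho}(z).
\end{equation}
Suppose also that either all points of $\Gamma\cap B_{\rho}(z)$ are reflecting, or
$\langle\nu,\D\pi\rangle\leq-\kappa$ in $B_{\rho}(z)$. Then $w$ is
$\theta^{\alpha}\varepsilon$-flat in $B_{\theta\rho}(z)$, with a function $\pi'$
such that $|\D\pi'-\D\pi|\leq C_{0}\varepsilon$.
\end{enumerate}
\end{lema}

\begin{rem}\label{graph}
Suppose that $w$ is $C\rho^{\alpha}$-flat in $B_{\rho}(z)$, with a function
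$\pi_{z,\rho}$, for all small $\rho$ and all $z\in\Gamma$ near $x_{0}$. Comparing two
such approximations on a ball where both are positive, we get
$|\D\pi_{z,\rho}-\D\pi_{z',\rho'}|\leq C\rho^{\alpha}$ whenever
$|z-z'|\leq\rho/2$ and $\rho/4\leq\rho'\leq\rho/2$. So $\D\pi_{z,\rho}$ converges as
$\rho\to0$ to a non-zero vector which is $\alpha$-H\"older in $z$. By Lemma
\ref{L3}(i), this vector is normal to $\Gamma$ at $z$, uniformly in $z$, with $\cC$
on one side and $\inte\cN$ on the other. Hence $\Gamma$ is a $\hol^{1,\alpha}$
hypersurface which separates these two sets.
\end{rem}

\subsection{Proof of Theorem \ref{T2} under condition (a)}

Here we use Lemma \ref{L3} with $\kappa=1$ and the first alternative in (ii).

\emph{Step 1: flatness at all small scales.} Let $x\in\cC$ and let $z\in\Gamma$ be a
nearest point. By \eqref{fit}, $\D w(z)=0$. In $B_{\dd(x)}(x)$ we have $w\geq0$ and
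$|\tr[a\D^{2}w]|\leq2$. If $w(x)/\dd(x)^{2}$ were large, Harnack's inequality and
Hopf's barrier would give $\D w(z)\neq0$. Hence $w\leq C\dd^{2}$, and \eqref{i1} and
\eqref{i3} yield
\begin{equation}\label{triv}
|\D^{2}w|+\dd|\D^{3}w|+\dd|\D^{3}u|\leq C\quad\text{in }\cC.
\end{equation}
Since $\D w$ is continuous and vanishes on $\cN$, it follows that $w\in\hol^{1,1}$.

Consider $r^{-2}w(x_{0}+r\,\cdot)$ along a sequence $r\to0$ that realizes the upper
density of $\cN$. A subsequence converges locally in $\hol^{1}$ to a function
$U\geq0$ on $\R^{d}$ with bounded Hessian. It satisfies
$\Delta U=\mathbf 1_{\{U>0\}}$ and $|\{U=0\}|>0$, and $0\in\partial\{U>0\}$ by
\eqref{nd}. We use two theorems of Caffarelli \cite{Ca77,Ca98}: such a function is
convex, and each of its blow-ups at $0$ is either a quadratic polynomial with
Laplacian $1$ or $\frac12(\langle x,e\rangle^{+})^{2}$ with $|e|=1$. The convex set
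$\{U=0\}$ contains $0$ and has an interior point. So the blow-ups vanish on an open
cone, and they are of the second kind.

Put $\varepsilon_{1}=\theta^{2}\varepsilon_{0}$. By a diagonal argument there are
arbitrarily small $r$ such that $w$ is $\varepsilon_{1}/4$-flat in $B_{2r}(x_{0})$.
Then $w$ is $\varepsilon_{1}$-flat in $B_{r}(z)$ for each
$z\in\Gamma\cap B_{r}(x_{0})$. If $r$ is small, \eqref{i2} and Theorem \ref{T1} give
\eqref{small} with $\varepsilon=\varepsilon_{1}$ for all $\rho\leq r$. Fix such an
$r$. Iterating Lemma \ref{L3}, we see that
\begin{equation}\label{flat0}
w\text{ is $\varepsilon_{0}$-flat in }B_{\rho}(z)\quad\text{for all }
z\in\Gamma\cap B_{r}(x_{0})\text{ and }\rho\leq r.
\end{equation}
In particular, by Lemma \ref{L3}(i), $\cN$ is the closure of its interior near
$x_{0}$.

\emph{Step 2: a flow box.} A backward trajectory $s\mapsto\Phi_{-s}y$ cannot leave
$\inte\cN$ near $x_{0}$, because its exit point would be a point of $\Gamma$ with
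$\lambda>0$. By continuity, the backward flow also preserves $\cN$. Therefore
\begin{equation}\label{mono}
\dd(\Phi_{s}x)\geq\tfrac12\dd(x)\quad\text{for $x$ near $x_{0}$ and small }s\geq0.
\end{equation}
It also follows that $\Phi_{-s}x_{0}\in\inte\cN$ and $\Phi_{s}x_{0}\in\cC$ for all
small $s>0$.

We have $\nu(x_{0})\neq0$ because $x_{0}$ is reflecting, and $\nu\in\hol^{1}$ by
Theorem \ref{T1}. So $(y,s)\mapsto\Phi_{s}y$, with $y-x_{0}\perp\nu(x_{0})$, is a
$\hol^{1}$ chart near $x_{0}$. Given a small $\delta>0$, choose
$\delta'\in(0,\delta)$ such that $\Phi_{s}y\in\cC$ and $\Phi_{-s}y\in\inte\cN$
whenever $|y-x_{0}|\leq\delta'$ and $\delta/2\leq s\leq\delta$. Define
\[
Q=\{\Phi_{s}y:|y-x_{0}|<\delta',\ |s|<\delta\},\qquad
\omega(\Phi_{s}y)=\delta'-|y-x_{0}|,
\]
and let $Q'$ be the part of $Q$ where $|s|\leq\delta/2$. There is $c>0$, independent
of $\delta$ and $\delta'$, such that for $x\in Q'$ the ball $B_{c\omega(x)}(x)$ lies
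in $Q$ and $\omega\geq\omega(x)/2$ on it. For $\tau>0$ put
\[
S=1+\sup_{Q\cap\cC}\ \dd\,|\D^{3}u|\Big(\frac{\omega}{\dd+\tau}\Big)^{\alpha}.
\]
This number is finite by \eqref{triv}. We shall bound it independently of $\tau$.

\emph{Step 3: the estimate for $w$.} We claim that
\begin{equation}\label{west}
\dd\,|\D^{3}w|\leq CS\Big(\frac{\dd+\tau}{\omega}\Big)^{\alpha}\quad
\text{in }Q'\cap\cC,
\end{equation}
with $C$ independent of $\delta,\delta',\tau$. Fix $x\in Q'\cap\cC$, let
$z\in\Gamma$ be a nearest point, and put
$\varepsilon(\rho)=C_{1}S[(\rho+\tau)/\omega(x)]^{\alpha}$, where $C_{1}$ is a large
constant. If $\varepsilon(2\dd(x))\geq\varepsilon_{0}$, then \eqref{west} follows
from \eqref{triv}.

Otherwise define $\bar\rho>2\dd(x)$ by $\varepsilon(\bar\rho)=\varepsilon_{0}$. If
$C_{1}$ is large, then $\bar\rho\leq c\omega(x)/2$, so that
$B_{\bar\rho}(z)\subset B_{c\omega(x)}(x)$. Since $|\D F|\leq C(1+|\D^{3}u|)$, for
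$\rho\leq\bar\rho$ and $C_{1}$ large we have
\[
\rho+\dd|\D F|\leq CS\Big(\frac{\rho+\tau}{\omega(x)}\Big)^{\alpha}
\leq\eta\,\varepsilon(\rho)\quad\text{in }\cC\cap B_{\rho}(z).
\]
Also $\varepsilon(\theta\rho)\geq\theta^{\alpha}\varepsilon(\rho)$. Starting from
\eqref{flat0} at the scale $\bar\rho$, Lemma \ref{L3} shows that $w$ is
$\varepsilon(\rho)$-flat in $B_{\rho}(z)$ for every $\rho=\theta^{k}\bar\rho$.

Choose such a $\rho$ in $[2\dd(x),2\dd(x)/\theta)$. Since $w>0$ on
$B_{\dd(x)/2}(x)$, Lemma \ref{L3}(i) gives
$\pi>-C_{0}\sqrt{\varepsilon_{0}}\rho>-\dd(x)/8$ there. Hence $\pi>0$ on
$B_{\dd(x)/4}(x)$. We apply \eqref{i3} with $\Pi=\frac12\pi^{2}$, and we bound
$\Theta(x,\dd(x)/2)$ by $C\dd(x)\sup_{B_{\dd(x)/2}(x)}|\D^{3}u|$. This gives
\eqref{west}.

\emph{Step 4: the estimate for $u$.} Differentiating $w=-H(x,\D u)$ three times, we
get
\[
|\partial_{\nu}\D^{3}u|\leq|\D^{3}w|+C(1+|\D^{3}u|)\quad\text{in }\cC.
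\]
The part of $Q$ where $s\geq\delta/2$ is compactly contained in $\cC$, so
$|\D^{3}u|\leq C_{\delta}$ there, with $C_{\delta}$ independent of $\tau$. The
trajectory from $x\in Q'\cap\cC$ reaches this part within time $\delta$. Along it
$\omega$ is constant and \eqref{mono} holds. Since $(\dd+\tau)^{\alpha}/\dd$
decreases in $\dd$, \eqref{west} and Gronwall's inequality give
\[
|\D^{3}u(x)|\leq C_{\delta}+\frac{C\delta S}{\dd(x)}
\Big(\frac{\dd(x)+\tau}{\omega(x)}\Big)^{\alpha}.
\]
Thus $S\leq C_{\delta}+C\delta S$. We fix $\delta$ with $C\delta\leq\frac12$ and let
$\tau\to0$. The result is
\begin{equation}\label{hold}
|\D^{3}u|+|\D^{3}w|\leq C\dd^{\alpha-1}\quad\text{in $\cC$, near }x_{0}.
\end{equation}
Now \eqref{small} holds with $\varepsilon=C\rho^{\alpha}$. By \eqref{flat0} and Lemma
\ref{L3}, $w$ is $C\rho^{\alpha}$-flat in $B_{\rho}(z)$ for small $\rho$ and
$z\in\Gamma$ near $x_{0}$. By Remark \ref{graph}, $\Gamma$ is a $\hol^{1,\alpha}$
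hypersurface, and then \eqref{hold} gives
$u,w\in\hol^{2,\alpha}(\cC\cup\Gamma)$. The hypotheses hold at every point of this
hypersurface near $x_{0}$, so one neighborhood serves for all $\alpha$. \qed

\subsection{Proof of Theorem \ref{T2} under condition (b)}

We show that (b) implies (a), together with transversality. Put
$\kappa=-\frac12\langle\nu(x_{0}),e\rangle>0$.

\emph{Step 1: the blow-up.} Fix $K>0$. For large $j$, a trajectory that starts in
$B_{4Kr_{j}}(x_{0})$ reaches $\{\langle x-x_{0},e\rangle\geq Kr_{j}\}$ within time
$CKr_{j}$, and by (b) it is then in $\cC$. By Lemma \ref{L1}, for large $j$,
\begin{equation}\label{b1}
G\leq CKr_{j}\ \text{ in }B_{4Kr_{j}}(x_{0}),\qquad
w\leq CK^{2}r_{j}^{2}\ \text{ in }B_{Kr_{j}}(x_{0}),
\end{equation}
with $C$ independent of $K$. By Lemma \ref{L1}(i) and the De Giorgi--Nash estimate
\cite[Thm.~8.24]{GT}, a subsequence of $r_{j}^{-2}w(x_{0}+r_{j}\,\cdot)$ converges
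locally uniformly. Its limit $U$ satisfies $0\leq U\leq C|x|^{2}$, vanishes where
$\langle x,e\rangle\leq0$, and has Laplacian $1$ where $\langle x,e\rangle>0$. By odd
reflection and Liouville's theorem,
$U=\frac12\langle x,e\rangle^{2}+\langle x,e\rangle\langle x,e'\rangle$ in the latter
half-space, for some $e'\perp e$. Since $U\geq0$, we have $e'=0$.

\emph{Step 2: iteration.} Fix $\varepsilon_{1}\in(0,\varepsilon_{0}]$, small in terms
of $\kappa$ and the constants of Lemma \ref{L3}. Let $r=r_{j}$ with $j$ large in the
subsequence, and let $z\in\Gamma\cap B_{r}(x_{0})$. We prove by induction that $w$ is
$\varepsilon_{1}\theta^{\alpha k}$-flat in $B_{\rho_{k}}(z)$, where
$\rho_{k}=\theta^{k}r$, with functions $\pi_{k}$ such that
\[
\D\pi_{0}=e,\qquad|\D\pi_{k+1}-\D\pi_{k}|\leq C_{0}\varepsilon_{1}\theta^{\alpha k}.
\]
The case $k=0$ follows from Step 1. Suppose that the statement holds up to $k$. Since
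$\varepsilon_{1}$ and $r$ are small, $\langle\nu,\D\pi_{i}\rangle\leq-\kappa$ in
$B_{r}(z)$ for all $i\leq k$. By Lemma \ref{L3}(i), there is then a fixed small $c>0$
such that each trajectory from $B_{c\rho_{i}}(z)$ enters $\cC$ within time
$C\rho_{i}$. Combining this with Lemma \ref{L1}(ii) and \eqref{b1}, we get
$G\leq C\rho$ in $B_{2\rho}(z)$ for all $\rho\in[\rho_{k},r]$.

Let $x\in\cC\cap B_{\rho_{k}}(z)$ and $\rho\leq r$. In $B_{\rho}(x)$, the function
$\tr[a(x)\D^{2}u]$ differs from a constant by at most $C\max\{\rho,\rho_{k}\}$.
Subtract from $u$ the solution of the Dirichlet problem with this difference as
right side and zero boundary values. The Hessian of what remains solves a
homogeneous equation with constant coefficients. Hence
\[
\Theta(x,q\rho)\leq Cq\,\Theta(x,\rho)+Cq^{-d/2}\max\{\rho,\rho_{k}\},
\qquad0<q<\tfrac12.
\]
Fix $q$ with $Cq\leq\frac12q^{\alpha}$ and iterate. We obtain
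$\Theta(x,\rho)\leq C\theta^{\alpha k}[\Theta(x,r)+r]$ for all $\rho\leq\rho_{k}$.
By \eqref{i2},
\[
\rho_{k}+\dd(x)|\D F(x)|\leq C\theta^{\alpha k}[\Theta(x,r)+r].
\]
By Theorem \ref{T1}, the right side is at most
$\eta\varepsilon_{1}\theta^{\alpha k}$ once $j$ is large, uniformly in $k$, $z$ and
$x$. Lemma \ref{L3}(ii), with its second alternative, completes the induction.

By Remark \ref{graph}, $\Gamma$ is a $\hol^{1,\alpha}$ hypersurface near $x_{0}$
which separates $\cC$ from $\inte\cN$. The field $-\nu$ is transversal to it and
points into $\cC$. So all its points are reflecting, and (a) holds. \qed

\subsection{Proof of Theorem \ref{T2}. Higher regularity}

Suppose that $\nu(x_{0})$ is not tangent to $\Gamma$. Then $-\nu$ points into $\cC$,
and
\begin{equation}\label{trans}
\dd(\Phi_{s}x)\geq c[\dd(x)+s]\quad\text{for $x\in\cC$ near $x_{0}$ and small }s\geq0.
\end{equation}
We prove by induction on $k\geq2$ that, locally along this portion of $\Gamma$,
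$\Gamma\in\hol^{k-1,\alpha}$ and $u,w\in\hol^{k,\alpha}(\cC\cup\Gamma)$. The case
$k=2$ has been established.

Assume the statement for $k$. Interior Schauder estimates, first for $u$ and then
for $w$, give $|\D^{k+i}u|+|\D^{k+i}w|\leq C_{i}\dd^{\alpha-i}$ for $i\geq1$.
Differentiating $w=-H(x,\D u)$ a total of $k+2$ times, we deduce that
$|\partial_{\nu}\D^{k+2}u|\leq C\dd^{\alpha-2}$. Integration along the flow, with
\eqref{trans}, yields $|\D^{k+2}u|\leq C\dd^{\alpha-1}$. Hence
$u\in\hol^{k+1,\alpha}(\cC\cup\Gamma)$, and $F$ extends from $\cC$ to a
$\hol^{k-1,\alpha}$ function near $\Gamma$.

We now use the theorem of Kinderlehrer and Nirenberg \cite{KN}: if $\Gamma$ is
$\hol^{1}$, $w\in\hol^{2}(\cC\cup\Gamma)$, $w=|\D w|=0$ on $\Gamma$, and
$\tr[a\D^{2}w]=F$ in $\cC$, where $a,F\in\hol^{n,\alpha}$, $n\geq1$ and $F>0$ on
$\Gamma$, then $\Gamma\in\hol^{n+1,\alpha}$. It gives $\Gamma\in\hol^{k,\alpha}$.
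Finally, $\partial_{i}w$ vanishes on $\Gamma$ and
\[
\tr[a\D^{2}\partial_{i}w]=\partial_{i}F-\tr[(\partial_{i}a)\D^{2}w]
\in\hol^{k-2,\alpha}(\cC\cup\Gamma).
\]
Boundary Schauder theory gives $w\in\hol^{k+1,\alpha}(\cC\cup\Gamma)$, which closes
the induction.

On the side of $\cN$, the graph of $\D u$ is swept out by the solutions of
\eqref{ham} issued from the smooth manifold $\{(y,\D u(y)):y\in\Gamma\}$. Since $\nu$
is transversal to $\Gamma$, $u$ is smooth up to $\Gamma$ from this side too. As
$u\in\hol^{2}$, we get $u\in\hol^{2,1}$. The function $\tr[a\D^{2}w]$ jumps from $0$
to $F>0$ across $\Gamma$, so $u\notin\hol^{3}$. \qed

\section{Probabilistic part}\label{S5}

\begin{proof}[Proof of Theorems \ref{M1} and \ref{M2}]
By \eqref{hjb}, $u=V_{\ell}$ solves \eqref{loc} in $\Omega=\set_{\ell}$, with
\[
a=a_{\ell},\qquad f=c_{\ell}u+\langle b_{\ell},p\rangle-h_{\ell},\qquad
H=\tfrac12(|p|^{2}-g_{\ell}^{2}).
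\]
Thus $\nu=\D V_{\ell}$. In view of Theorems \ref{T1} and \ref{T2} and of
\eqref{fit}, it remains to check that $x\in\cN_{\ell}$ is a jump point if and only if
$\lambda(x)>0$.

Along a trajectory $\gamma$ in $\cN_{\ell}$ we have $|\gamma'|=g_{\ell}>0$ and
$-\frac{\der}{\der s}V_{\ell}(\gamma)=g_{\ell}|\gamma'|$. So $\lambda(x)>0$ implies
\eqref{jump}. Conversely, let \eqref{jump} hold and parametrize $\gamma$ by arc
length. Since $|\D V_{\ell}|\leq g_{\ell}$, we must have
$-\langle\D V_{\ell},\gamma'\rangle=g_{\ell}$ a.e. Hence $\gamma$ lies in
$\cN_{\ell}$ and $\gamma'=-\D V_{\ell}/g_{\ell}$. It is therefore a reparametrized
trajectory, and $\lambda(x)>0$.
\end{proof}

This argument also shows that a maximal optimal displacement from $x$ either tends
to $\partial\set_{\ell}$ or ends at the reflecting point $\Phi_{\lambda(x)}x$.

\subsection{About optimal controls}

Assume that the data are smooth. Let $\Gamma_{\ell}^{*}$ be the relatively open part
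of $\Gamma_{\ell}$ to which the last assertion of Theorem \ref{M2} applies. On
$\cC_{\ell}\cup\Gamma_{\ell}^{*}$ an optimal action can be described without
penalization: keep the regime, and reflect in the direction $-\D V_{\ell}$.

\begin{prop}
Let $K\subset\cC_{\ell}\cup\Gamma_{\ell}^{*}$ be compact and let $x\in K$. Up to the
exit time $\tau_{K}$ from $K$, the equation
\[
\der X_{t}=-b_{\ell}(X_{t})\der t+\sigma_{\ell}(X_{t})\der W_{t}
-\frac{\D V_{\ell}(X_{t})}{g_{\ell}(X_{t})}\der\zeta_{t},\qquad X_{0}=x,
\]
has a pathwise unique continuous strong solution such that
$X_{t}\in\cC_{\ell}\cup\Gamma_{\ell}^{*}$ and the non-decreasing process $\zeta$
grows only when $X_{t}\in\Gamma_{\ell}^{*}$. For every bounded stopping time
$\tau'\leq\tau_{K}$,
\[
V_{\ell}(x)=\E\bigg[\int_{0}^{\tau'}e^{-r(t)}[h_{\ell}(X_{t})\der t
+g_{\ell}(X_{t})\der\zeta_{t}]+e^{-r(\tau')}V_{\ell}(X_{\tau'})\bigg].
\]
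\end{prop}

\begin{proof}
In a smooth bounded domain with a smooth oblique reflection field, an equation with
Lipschitz coefficients has a pathwise unique strong solution \cite{LS,DI}. By
Theorem \ref{M2}, near each point of $K$ the set $\cC_{\ell}$ and the field
$-\D V_{\ell}/g_{\ell}$ agree with such a domain and such a field. A finite cover of
$K$ and successive stopping give the first assertion. Since $V_{\ell}$ is $\hol^{2}$
near $K$, It\^o's formula applies to $e^{-r(t)}V_{\ell}(X_{t})$. The identity follows
because $[c_{\ell}-\dif_{\ell}]V_{\ell}=h_{\ell}$ on $K$ and
$|\D V_{\ell}|=g_{\ell}$ on $\Gamma_{\ell}^{*}$.
\end{proof}

\section{Conclusions and some further work}\label{S6}

For non-degenerate diffusions and smooth gradient constraints, smooth fit needs
neither convexity nor low dimension. Outside the switching region, it holds at every
free boundary point from which no jump is optimal. At the non-degenerate points of
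positive density of a reflecting portion, the free boundary is a $\hol^{1,\alpha}$
hypersurface, and it is smooth where the optimal direction is transversal.

We have not constructed an optimal strategy for \eqref{vf} on the whole of $\set$.
Remark \ref{ex}(ii) shows that, in general, such a construction cannot rest on
$\hol^{1}$ regularity of the entire free boundary. The following questions are also
not answered here.
\begin{enumerate}
\item What is the shape of $\Gamma_{\ell}$ near a non-degenerate reflecting point
that is a limit of jump points of $\Gamma_{\ell}$, and near the switching region?
\item Are degenerate reflecting points absent for generic data?
\item Does Theorem \ref{T1} hold when $\tr[a\D^{2}u]$ is replaced by a Bellman
operator, as happens when the switching costs vanish?
\end{enumerate}

\appendix
\section{Appendix}

\subsection{Verification of Lemma \ref{L1}}

\begin{proof}[Proof of Lemma \ref{L1}]
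(i) We sum over repeated indices. Almost everywhere,
$\partial_{j}w=-H_{x_{j}}-\nu_{k}\partial_{kj}u$, and therefore
\[
(a\D w+G\nu)_{i}=A^{j}_{ik}\,\partial_{k}(\partial_{j}u)-a_{ij}H_{x_{j}}-f\nu_{i},
\qquad A^{j}_{ik}=\nu_{i}a_{kj}-\nu_{k}a_{ij}.
\]
The last two terms are Lipschitz functions of $x$. The coefficients $A^{j}_{ik}$ are
Lipschitz and antisymmetric in $(i,k)$. Hence
$\partial_{i}(A^{j}_{ik}\partial_{k}\varphi)
=(\partial_{i}A^{j}_{ik})\partial_{k}\varphi$ for smooth $\varphi$, and by
approximation also for $\varphi=\partial_{j}u$. This is bounded.

(ii) Let $\varphi\geq0$ be Lipschitz with compact support in $B_{R}$, and put
$\chi=(1-w/\varepsilon)^{+}$. We test (i) with $\varphi\chi$. Since $\D w=0$ a.e.\ on
$\cN$, we have $G\,\D\chi=0$ and $G\chi=G$ a.e. Also
$\langle a\D w,\D\chi\rangle\leq0$. Thus
\[
-\int G\langle\nu,\D\varphi\rangle\leq C\int\varphi
+\int\chi\langle a\D w,\D\varphi\rangle.
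\]
The last integral tends to $0$ with $\varepsilon$, so it can be omitted.

Let $\psi\geq0$ be Lipschitz with compact support in $\cC\cap B_{3R/4}$, and put
$\varphi_{s}=\psi\circ\Phi_{s}$ for $0\leq s\leq t_{0}$. Then
$\partial_{s}\varphi_{s}=-\langle\nu,\D\varphi_{s}\rangle$ a.e., and
$\int G\varphi_{0}=0$. As the flow is bi-Lipschitz,
\[
\int G\varphi_{s}\leq C\int_{0}^{s}\Big(\int\varphi_{s'}\Big)\der s'
\leq Cs\int\varphi_{s}.
\]
Hence $G\leq Cs$ a.e.\ on $\{x\in B_{R/2}:\Phi_{s}x\in\cC\}$. Since $\cC$ is open,
the infimum that defines $\lambda$ can be taken over rational $s$. This proves (ii)
where $\lambda<t_{0}$. Elsewhere it follows from the boundedness of $G$.

(iii) By (i), $w\geq0$ solves $\dv(a\D w)=-\dv(G\nu)+O(1)$. The assertion is the
inhomogeneous Harnack inequality \cite[Thms.~8.17 and 8.18]{GT}.
\end{proof}

\subsection{Verification of Lemma \ref{L2}}

\begin{proof}[Proof of Lemma \ref{L2}. Eq. \eqref{mv}]
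Put $E=E(s,32\rho)$. By Lemma \ref{L1}(ii), on $E$ the function
$\tr[a(z_{s})\D^{2}u]$ is a constant plus a function $\phi$ with
$|\phi|\leq C[\rho+L(s,32\rho)]$. Let $u_{1}$ solve
$\tr[a(z_{s})\D^{2}u_{1}]=\phi$ in $E$ with $u_{1}=0$ on $\partial E$. Then
$\fint_{E}|\D^{2}u_{1}|^{2}\leq C\sup|\phi|^{2}$. After the affine change of
variables that turns $E$ into a ball, the entries of $\D^{2}(u-u_{1})$ are harmonic.
So their averages over $E$ and over $E(s,\rho)$ coincide, and \eqref{mv} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}. Eq. \eqref{mh} and the last assertion]
We may assume that $L(s,\rho)>0$. Put $\Lambda=L(s,\rho)-\rho$, and choose
$y\in\overline B_{\rho}(x)$ with $\Phi_{s}y\in\cN$ and
$\lambda(\Phi_{s}y)=\Lambda$. Let $\gamma(s')=\Phi_{s+s'}y$ for $0\leq s'\leq h$, and
put $h'=\min\{h,\Lambda\}$. Then
\[
\gamma([0,h'])\subset\cN,\qquad h-h'\leq\rho,\qquad|\gamma(s')-z_{s+s'}|\leq2\rho.
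\]
The point $\gamma(h')=\Phi_{s+h}(\Phi_{h'-h}y)$ belongs to $Z(s+h,2\rho)\cap\cN$.
This proves the last assertion.

Put $N=\rho+h+L(s+h,32\rho)$. Since $\lambda\leq h+\lambda\circ\Phi_{h}$, we have
$\lambda\leq N$ on both $Z(s,32\rho)$ and $Z(s+h,32\rho)$. These sets contain
$B_{14\rho}(\gamma(0))$ and $B_{14\rho}(\gamma(h))$, respectively. By Lemma
\ref{L1}(ii),
\begin{equation}\label{GN}
G\leq CN\quad\text{a.e. in }B_{14\rho}(\gamma(0))\cup B_{14\rho}(\gamma(h)).
\end{equation}
The arc $\gamma([h',h])$ lies in $\overline B_{\rho}(\gamma(h))$ and contains a zero
of $w$. By Lemma \ref{L1}(iii), $w\leq C\rho N$ on it. Therefore
$\int_{0}^{h}w(\gamma)\leq C\rho^{2}N$.

Let $v$ be given by \eqref{v}. Then $v(0)=0$. By \eqref{tay} and $w\geq0$, we have
$v\geq-C\rho^{2}N$ in $B_{14\rho}(0)$. Moreover,
\[
\D^{2}v(\xi)=\D^{2}u(\gamma(h)+\xi)-\D^{2}u(\gamma(0)+\xi).
\]
Since $a$ and $f(\cdot,u,\D u)$ are Lipschitz, \eqref{GN} gives
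$|\tr[a(z_{s})\D^{2}v]|\leq CN$ in $B_{14\rho}(0)$. Harnack's inequality, applied to
$v+C\rho^{2}N$, now yields $|v|\leq C\rho^{2}N$ in $B_{6\rho}(0)$. By the interior
$\sob^{2,2}$ estimate,
\[
\fint_{B_{3\rho}(0)}|\D^{2}v|\leq CN.
\]

Finally, the ellipsoids $E_{0}=E(s,\rho)-\gamma(0)$ and
$E_{1}=E(s+h,\rho)-\gamma(h)$ lie in $B_{3\rho}(0)$. Their centers differ by at most
$\int_{0}^{h}|\nu(z_{s+s'})-\nu(\gamma(s'))|\der s'\leq Ch\rho$. The matrices
$a(z_{s})^{1/2}$ and $a(z_{s+h})^{1/2}$ differ by at most $Ch$. So the symmetric
difference of $E_{0}$ and $E_{1}$ has measure at most $Ch\rho^{d}$. As $\D^{2}u$ is
bounded,
\[
|M(s+h,\rho)-M(s,\rho)|\leq\fint_{E_{0}}|\D^{2}v|+Ch\leq CN.\qedhere
\]
\end{proof}

\subsection{Verification of Lemma \ref{L3}}

\begin{proof}[Proof of Lemma \ref{L3}]
We replace $w$ by $\rho^{-2}w(z+\rho\,\cdot)$, and keep the same letters for the
rescaled objects. Balls are now centered at $0$. After a rotation, $\pi=\mu y$, where
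$\frac12\leq\mu\leq2$ and $y=x_{d}-t$ for some $t\in\R$. Write $x=(x',x_{d})$ and
$P=\frac12(\pi^{+})^{2}$.

(i) Where $\pi\geq2\sqrt{\varepsilon}$ we have $w\geq\varepsilon$. If
$x\in B_{7/8}$ and $\pi(x)\leq-C_{2}\sqrt{\varepsilon}$, then $w\leq\varepsilon$ on
$B_{C_{2}\sqrt{\varepsilon}/2}(x)$. For a large constant $C_{2}$, \eqref{nd} then
shows that $x\notin\overline{\cC}$. This proves (i) for any $C_{0}\geq C_{2}$.

(ii) Put $\varrho=4C_{2}\sqrt{\varepsilon}$ and
$\beta=\varepsilon+\sup_{B_{1}}|a-I|+\sup_{\cC\cap B_{1}}|F-1|$. By Theorem
\ref{T1}, $\beta\to0$ as $\varepsilon_{0},r_{*}\to0$. By the proof of (i),
$|t|\leq\varrho/2$, and in $B_{7/8}$ we have $w=P=0$ where $y\leq-\varrho$ and
$\dd\geq y/8$ where $y\geq\varrho$.

Let $\phi=F-\langle a\D\pi,\D\pi\rangle$ in $\cC$. In the convex set
$B_{7/8}\cap\{y\geq\varrho\}$, \eqref{small} gives
\begin{equation}\label{phi}
\tr[a\D^{2}(w-P)]=\phi,\qquad|\D\phi|\leq C\eta\varepsilon/y.
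\end{equation}
Since $|w-P|\leq\varepsilon$, the maximum principle shows that
$|\phi|\leq C\varepsilon$ at the point $(0,\frac12)$. It follows that
$|\mu^{2}-1|\leq C\beta$ and
\begin{equation}\label{phi2}
|\phi|\leq C\varepsilon y^{-1/2}\ \text{ in }B_{7/8}\cap\{y\geq\varrho\},\qquad
|\phi|\leq C\beta\ \text{ in }\cC\cap B_{1}.
\end{equation}

\emph{A barrier.} Fix $\bar x'$ with $|\bar x'|\leq\frac12$. On the cylinder
$Y=\{|x'-\bar x'|<\frac14,\ -\varrho<y<\frac14\}\subset B_{7/8}$, define
\[
\psi=16\varepsilon|x'-\bar x'|^{2}+A\varepsilon(y+2\varrho)^{1/2}
+A\beta\varrho^{2}\big(1-e^{-(y+\varrho)/\varrho}\big).
\]
If $A$ is a large fixed constant, then $|w-P|\leq\psi$ on $\partial Y$, and by
\eqref{phi2} we have $\tr[a\D^{2}\psi]<-|\phi|$ in $Y\cap\cC$. We claim that, for
small $\beta$,
\begin{equation}\label{bar}
|w-P|\leq\psi\quad\text{in }Y.
\end{equation}

Suppose that $w-P-\psi$ has a positive maximum at $x^{*}\in Y$. Then
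$x^{*}\in\cC$. The function $P$ is touched from above at $x^{*}$ by a quadratic
polynomial with Hessian $\D\pi\otimes\D\pi$. Hence
$\phi-\tr[a\D^{2}\psi]\leq0$ at $x^{*}$, which is impossible.

Suppose that $P-\psi-w$ has a positive maximum at $x^{*}\in Y$. Then $y>0$ at
$x^{*}$. If $x^{*}\in\cC$, we get $-\phi-\tr[a\D^{2}\psi]\leq0$ there, which is again
impossible. So $w(x^{*})=0$, and $P-\psi$, minus a constant, touches $w$ from below
at $x^{*}$. At this point $P>\psi$, and so
\[
y\geq c(\varepsilon^{5/8}+\beta^{1/2}\varrho),\qquad\text{while}\qquad
|\D\psi|\leq C(\varepsilon^{3/4}+\beta\varrho).
\]
Therefore $\D(P-\psi)(x^{*})=\mu y\,[\D\pi+o(1)]\neq0$ as $\beta\to0$. Under the
first alternative of (ii), $\D w=0$ on $\cN$ by \eqref{fit}, a contradiction. Under
the second, $P-\psi$ has a positive derivative along the flow at $x^{*}$. Then
$w(\Phi_{s}x^{*})>0$ for small $s>0$, so $x^{*}$ is reflecting, and \eqref{fit} gives
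the same contradiction. This proves \eqref{bar}.

Taking $x'=\bar x'$ in \eqref{bar}, we get
\begin{equation}\label{bar2}
\frac{|w-P|}{\varepsilon}\leq A(y+2\varrho)^{1/2}+C\beta\qquad
\text{for }|x'|\leq\tfrac12,\ -\varrho\leq y\leq\tfrac14.
\end{equation}

\emph{Compactness.} Consider any sequence of configurations that satisfy the
hypotheses with $\eta,\varepsilon_{0},r_{*}\to0$. By \eqref{phi}, \eqref{phi2},
\eqref{bar2} and interior estimates, a subsequence of $(w-P)/\varepsilon$ converges
uniformly in $B_{1/2}$. The limit $v$ is continuous, satisfies $|v|\leq1$, and
vanishes for $x_{d}\leq0$. For $x_{d}>0$, $\Delta v$ is a constant of size at most
$C$. By odd reflection of $v-\frac12(\Delta v)x_{d}^{2}$, there is an affine function
$q$, with coefficients bounded by $C$, such that
\[
|v-x_{d}^{+}q|\leq C|x|^{3}\quad\text{in }B_{1/4}.
\]
Put $\pi'=\pi+\varepsilon q/\mu$. Then
$\frac12(\pi'^{+})^{2}=P+\varepsilon x_{d}^{+}q+o(\varepsilon)$ and $|\D\pi'|\to1$.
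Along the subsequence, for any fixed $\theta<\frac14$,
\[
|\D\pi'-\D\pi|\leq C\varepsilon,\qquad
\big|w-\tfrac12(\pi'^{+})^{2}\big|\leq[C\theta^{3}+o(1)]\,\varepsilon
\quad\text{in }B_{\theta},
\]
with $C$ independent of the sequence. Choose $C_{0}=\max\{C,C_{2}\}$, and choose
$\theta$ with $C\theta^{3}\leq\frac12\theta^{2+\alpha}$. Then no such sequence can
consist of counterexamples to (ii). Hence (ii) holds for all sufficiently small
$\eta$, $\varepsilon_{0}$ and $r_{*}$.
\end{proof}

\end{document}
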